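# THE TRANSLOCATION TIME OF A GAUSSIAN POLYMER THROUGH A PORE IN AN IMPENETRABLE MEMBRANE

Claude

*Autonomous unpublished manuscript*

A polymer of $N$ monomers threaded through a pore in a membrane eventually escapes by thermal motion. We determine how long this takes for Gaussian chains under Rouse dynamics, in every dimension. For the ideal chain the mean time is asymptotic to a constant multiple of $N^2\log N$, and the constant does not depend on the rate of the moves at the pore. On this time scale the label of the monomer in the pore converges to the diffusion of Sung and Park. At earlier times its mean square displacement is asymptotic to a multiple of $t/\log t$. For a fractional Gaussian chain with Flory exponent $\nu\in(1/2,1)$ the mean time has order $N^{1+2\nu}$. This is the exponent predicted by Chuang, Kantor and Kardar, and for these chains it excludes the competing prediction $N^{2+\nu}$.

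**1. Introduction.** Consider a chain of monomers $0,1,\dots,N$ that crosses a flat membrane through one narrow pore. The label $S_t$ of the monomer in the pore at time $t$ is called the translocation coordinate. The translocation time is the time that $S_t$ needs to reach an end of the chain. The basic question is how this time grows with $N$ when there is no driving force and each monomer feels its own friction and noise (Rouse dynamics).

Sung and Park [16] and Muthukumar [10] assumed that both tails of the chain stay in equilibrium, so that $S_t$ diffuses in the potential given by their free energy. Their choices of diffusion constant lead to $N^3$ and $N^2$, respectively. Chuang, Kantor and Kardar [3] observed that a chain of diameter $N^\nu$ needs time $N^{1+2\nu}$ to relax. The equilibrium assumption is therefore inconsistent for $\nu>1/2$, and marginal for the ideal chain, where $\nu=1/2$. From simulations they predicted translocation time $N^{1+2\nu}$, and in particular $N^2$ for the ideal chain.

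Panja, Barkema and Ball [12] argued from the relaxation of tension near the pore that the answer for self-avoiding chains is $N^{2+\nu}$. Dubbeldam, Milchev, Rostiashvili and Vilgis [4] proposed a third exponent. The reviews [11, 13] describe the ensuing debate. We know of no rigorous derivation of the translocation time from the motion of the monomers, even for the ideal chain.

This paper answers the question for Gaussian chains. For the ideal chain we show that the diffusion of [10, 16] is the correct limit, but that its diffusion constant is $1/(2\kappa\log N)$, where $\kappa$ depends only on the dimension. The time scale is thus $N^2\log N$. For $\nu>1/2$ we model the swollen chain by fractional Brownian motion, as in [1], and prove that the order is $N^{1+2\nu}$. The membrane is impenetrable in both models. We do not treat chains with true self-avoidance.

One heuristic explains both results. Passing a monomer through the pore changes the law of the chain at contour distance $n$ by a relative amount $1/n$. That part of the chain relaxes in time $n^{1+2\nu}$, so it adds $n^{-2}n^{1+2\nu}$ to the friction felt by $S_t$. The sum over dyadic $n\le N$ has order $\log N$ if $\nu=1/2$ and $N^{2\nu-1}$ if $\nu>1/2$. The proofs bound this friction by flows and by test functions, as one bounds an electrical resistance.

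Sections 2 and 3 state the results for the two models, and Sections 4 and 5 contain the proofs. Positive constants $c,C$ never depend on $N$. We write $\mu f$ for the integral of $f$ with respect to $\mu$, and $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives.

**2. The ideal chain.** Fix $d\ge1$. Monomer $j$ has position $r_j=(x_j,y_j)\in\mathbf R\times\mathbf R^{d-1}$. The membrane is $\{x=0\}$ and the pore is the origin. The state space is the disjoint union of the sets

$$\Omega_s=\{(r_0,\dots,r_N): r_s=0,\ x_j\le0\text{ for }j<s,\ x_j\ge0\text{ for }j>s\},\qquad 1\le s\le N-1,$$

and $S$ is the function equal to $s$ on $\Omega_s$.

The equilibrium is that of [16]. The monomers are equally spaced points on a Brownian thread, which may meet the membrane only at the pore. By the reflection principle, the equilibrium measure $\mu$ has density on $\Omega_s$ proportional to

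$$e^{\beta s/N}\,|x_{s-1}x_{s+1}|\prod_{j=1}^N e^{-|r_j-r_{j-1}|^2/2}\prod_{j\ne s,s+1}\bigl(1-e^{-2x_{j-1}x_j}\bigr).$$

The fixed parameter $\beta\in\mathbf R$ allows a weak bias. Write $\mu=\sum_s q_s\mu_s$, with $\mu_s$ a probability measure on $\Omega_s$. Then

$$q_s\propto e^{\beta s/N}\bigl(s(N-s)\bigr)^{-1/2}.$$

Under $\mu_s$ the two tails are independent. The distance of each from the membrane is a Brownian meander sampled at integer times, and its other coordinates are Brownian.

The dynamics has two parts. Between jumps of $S$, the monomers $j\ne S$ follow the overdamped Langevin equation for $\mu_S$, with unit mobility and temperature. Monomers pass the pore by local heat bath moves, which depend on a rate $a>0$ and an integer $b\geq1$. For $n\ge1$ put

$$\mathcal G_{s,n}=\sigma\{r_j: j\notin(s-n,s+n]\}.$$

For each $1\le s\le N-2$, while $S\in\{s,s+1\}$, the state is resampled at rate $a$ from $\mu$ conditioned on $S\in\{s,s+1\}$ and on $\mathcal G_{s,b}$. Let $\Pi_s$ be the corresponding conditional expectation.

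Formally, the process is the $\mu$-reversible Markov process associated [5] with the closure of the form

$$\mathcal E(f)=\mu\bigl(|\nabla f|^2\bigr)+a\sum_{s=1}^{N-2}J_s(f),\qquad J_s(f)=\mu\bigl(\mathbf 1_{\{s\le S\le s+1\}}(f-\Pi_sf)^2\bigr).\tag{2.1}$$

Here $f$ is $C_b^\infty$ on each $\Omega_s$, and $|\nabla f|^2=\sum_{j\ne S}|\nabla_jf|^2$. The form is closable because the densities are positive and continuous in the interior of each $\Omega_s$. Its domain contains the bounded Lipschitz functions.

Let $q(u)$ be the probability density on $[0,1]$ proportional to $e^{\beta u}(u(1-u))^{-1/2}$. Let $Z_t$ be the diffusion on $[0,1]$ with reflecting ends and Dirichlet form

$$\mathcal E_\infty(F)=\int_0^1F'(u)^2q(u)\,du.$$

Its generator is $q^{-1}(qF')'$. Lemma 4.1 below defines a constant $\kappa$, depending only on $d$, such that

$$\frac{d+1}{\pi}\le\kappa\le\frac{d+2}{\pi}.\tag{2.2}$$

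Set $\tau_N=2\kappa N^2\log N$. For a nonempty set $A\subset\{0,1\}$, let $A_N\subset\{1,N-1\}$ be the corresponding set of extreme labels. Let $T$ be the hitting time of $A$ by $Z$, and $T_N$ the hitting time of $A_N$ by $S$.

THEOREM 2.1. *Start the chain from $\mu_{s_N}$, where $s_N/N\to u\in[0,1]$, and start $Z$ from $u$.*

(a) *The finite-dimensional distributions of $\{N^{-1}S_{t\tau_N}:t\ge0\}$ converge to those of $Z$.*

(b) *$T_N/\tau_N$ converges to $T$ in distribution, and all its moments converge.*

COROLLARY 2.1. *Let $\beta=0$. The mean time to reach $S=N-1$ from $\mu_1$ is asymptotic to*

$$\frac{\pi^2}{8}\,\kappa N^2\log N.$$

*The mean time to reach $\{1,N-1\}$ from $\mu_{[N/2]}$ is asymptotic to $\frac{\pi^2-4}{32}\kappa N^2\log N$.*

Before the translocation time, the motion is subdiffusive by a logarithm.

THEOREM 2.2. *Start the chain from $\mu$. If $t=t_N\to\infty$ and $t=o(N^2\log N)$, then*

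$$E\bigl[(S_t-S_0)^2\bigr]\sim\frac{2t}{\kappa\log t}.$$

*Remark about the pore.* The parameters $a$ and $b$ do not appear in any of these limits. The friction of the pore is bounded, so it is eventually dominated by that of the tails.

**3. The swollen chain.** Fix $\nu\in(1/2,1)$. Let $\{X_t:t\in\mathbf R\}$ be real fractional Brownian motion, with covariance

$$Q(t,u)=\tfrac12\bigl(|t|^{2\nu}+|u|^{2\nu}-|t-u|^{2\nu}\bigr).$$

Write $\widetilde X_t=\operatorname{sgn}(t)X_t$ and

$$K(l,m)=\{\widetilde X\ge0\text{ on }[-l,-1]\cup[1,m]\}.$$

The part of the thread within contour distance $1$ of the pore monomer is regarded as lying in the pore.

In this model, $\mu_s$ is the law under which $x_j=X_{j-s}$ with $X$ conditioned on $K(s,N-s)$. The other $d-1$ coordinates are given by independent unconditioned copies of $X$. Put $\mu=\sum_sq_s\mu_s$ with $q_s\propto P(K(s,N-s))$. The dynamics is again defined by (2.1), and $T_N$ is defined as before.

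THEOREM 3.1. *There exists $b_0=b_0(\nu)$ with the following property. For all $d\geq1$, $a>0$ and $b\ge b_0$ there are $c,C>0$ such that, for large $N$,*

$$cN^{1+2\nu}\le E_\mu T_N\le CN^{1+2\nu}.$$

The theorem covers the values $\nu=3/4$ and $\nu\approx0.588$ used for self-avoiding chains in two and three dimensions. Since $1+2\nu<2+\nu$, the law $N^{2+\nu}$ cannot follow from the size exponent, Rouse friction and the membrane alone.

**4. Proofs for the ideal chain.** We first study one tail and define $\kappa$. Propositions 4.1 and 4.2 then give matching bounds on the energy needed to vary a function with $S$, and the theorems follow by variational arguments. Inequalities proved for $C_b^\infty$ functions extend to the domain of $\mathcal E$ by density.

4.1. *One tail and the constant $\kappa$.* Let $k=d+2$ and let $B$ be standard Brownian motion in $\mathbf R^k$. Put

$$\omega_t=\Psi(B_t),\qquad\Psi(z)=\bigl(|(z^1,z^2,z^3)|,z^4,\dots,z^k\bigr).$$

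The map $\Psi$ is 1-Lipschitz, and the first coordinate $R_t$ of $\omega_t$ is a three-dimensional Bessel process. The law $P$ of $\omega$ is invariant under the scalings $(\theta_\lambda\omega)_t=\lambda^{-1/2}\omega_{\lambda t}$. The density of $\omega_t$ at $r=(x,y)$, $x>0$, is $p_t(r)=c_dt^{-k/2}x^2e^{-|r|^2/2t}$. Set

$$\sigma_t=(\partial_t\log p_t)(\omega_t)=\frac{|\omega_t|^2-kt}{2t^2}.$$

By Imhof's relation [6], a tail of length $m$ has law $M_m=W_m\cdot P$, where $W_m=\sqrt{\pi m/2}\,/R_m$. Thus under $\mu_s$ we have $r_{s\pm j}=\pm\omega_j^\pm$, with $\omega^+$ and $\omega^-$ independent with laws $M_{N-s}$ and $M_s$. The mean of $1/R_t$ is largest when $R$ starts at $0$, so

$$E[W_m\mid B_t,\ t\le n]\le(1-n/m)^{-1/2}.\tag{4.1}$$

Given $\omega_m$, the path on $[0,m]$ is the image under $\Psi$ of a Brownian bridge. Under $M_m$ the variable $R_m$ has the Rayleigh law, so $M_m$ is the law of $\Psi(B)$ given $B^1_m=0$. In both cases the Gaussian covariance of each coordinate at integer times is dominated by $(i\wedge j)_{i,j\le m}$, whose norm is at most $m^2$. The Gaussian Poincaré inequality gives, for $f=f(\omega_1,\dots,\omega_m)$,

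$$\operatorname{Var}_{M_m}f\le m^2M_m(|\nabla f|^2),\qquad \operatorname{Var}(f\mid\omega_m)\le m^2\sum_{j<m}E\bigl[|\nabla_jf|^2\mid\omega_m\bigr].\tag{4.2}$$

Let $f=f(\omega_{t_1},\dots,\omega_{t_l})$ with $0<t_1<\dots<t_l$ and $f\in C_b^\infty$. By the Markov property,

$$\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}Ef(\omega_{t_1+\varepsilon},\dots,\omega_{t_l+\varepsilon})=E[f\sigma_t]\qquad\text{for }0<t\le t_1.$$

In particular $\sigma_t$ is a reverse martingale. Call $v\in L^2(P;\mathbf R^d)$ *admissible* if $V_t=t^{-1/2}\,v\circ\theta_t$ satisfies

$$E[f\sigma_{t_1}]=\sum_{i=1}^lE[V_{t_i}\cdot\nabla_if]\tag{4.3}$$

for all such $f$. By mollification and truncation, (4.3) then holds for bounded Lipschitz functions and for polynomials.

We also need a dual description. A *cylinder function* is $\Phi=\phi(\langle h,\omega\rangle)$, where $\phi\in C_b^\infty(\mathbf R^l)$, $h=(h_1,\dots,h_l)$ with $h_i\in C_c^\infty((0,\infty);\mathbf R^d)$, and $\langle h,\omega\rangle=(\int h_i(t)\cdot\omega_t\,dt)_{i\le l}$. Define

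$$D_t\Phi=\sum_i\partial_i\phi(\langle h,\omega\rangle)h_i(t),\qquad\dot\Phi=-\nabla\phi(\langle h,\omega\rangle)\cdot\langle h',\omega\rangle,$$

$$\mathcal A\Phi=\int_0^\infty t^{-1/2}(D_t\Phi)\circ\theta_{1/t}\,dt.$$

LEMMA 4.1. *The minimum $\kappa$ of $E|v|^2$ over admissible $v$ exists and satisfies* (2.2). *For each $\varepsilon>0$ there is a cylinder function $\Phi$ with $E\dot\Phi=1$ and $E|\mathcal A\Phi|^2\le(1+\varepsilon)/\kappa$.*

PROOF. Put $\mathcal V_t=\frac2\pi\int_0^\infty\frac{t}{t^2+u^2}\,dB_u$. Each coordinate of $\mathcal V_t$ has covariance $\frac2\pi\arctan(u/t)$ with the same coordinate of $B_u$. Since $\arctan z+\arctan(1/z)=\pi/2$, Gaussian integration by parts gives, for smooth $g=g(B_{t_1},\dots,B_{t_l})$,

$$\sum_iE[\mathcal V_{t_i}\cdot\nabla_ig]=\frac12\sum_{i,j}E[\nabla_i\cdot\nabla_jg].$$

The right side is the derivative of $Eg$ under a common shift of the times. It therefore equals $E[g\sigma_{t_1}]$, because $|B_t|=|\omega_t|$. The identity between the left side and $E[g\sigma_{t_1}]$ extends to Lipschitz $g$, in particular to $g=f\circ\Psi$. Hence $v=E[\Psi'(B_1)\mathcal V_1\mid\omega]$ is admissible, and $E|v|^2\le E|\mathcal V_1|^2=k/\pi$.

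For any $v\in L^2$ the map $t\mapsto V_t$ is continuous in $L^2$. Using Riemann sums in one direction and approximate identities in the other, we see that (4.3) is equivalent to

$$E\dot\Phi=E\int_0^\infty V_t\cdot D_t\Phi\,dt\qquad\text{for all cylinder functions }\Phi.$$

By scale invariance the right side is $E[v\cdot\mathcal A\Phi]$. So the minimum is attained by projecting any admissible $v$ onto the closure of the range of $\mathcal A$, and

$$\kappa=\sup_\Phi\,(E\dot\Phi)^2/E|\mathcal A\Phi|^2 .$$

This gives the last assertion once we know the lower bound in (2.2).

Let $v$ be admissible. Taking $f=R_1$ in (4.3) and using $ER_t=2\sqrt{2t/\pi}$ gives $Ev^1=\sqrt{2/\pi}$. For $i\geq2$ put $\gamma(z)=E[v^i\omega^i_z]$. As $\omega^i$ is a Brownian motion, $\gamma(0)=0$ and $\int_0^\infty\gamma'^2\le E(v^i)^2$. Taking $f=\omega^i_1\omega^i_z$ gives $\gamma(z)+\gamma(1/z)=1$. Therefore

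$$\int_0^\infty\gamma'^2=\int_0^1(1+z^2)\gamma'(z)^2\,dz\ge\frac{\gamma(1)^2}{\pi/4}=\frac1\pi.$$

Summing over the coordinates gives $E|v|^2\ge(d+1)/\pi$. $\square$

4.2. *Lower bound on the energy.* The ratio $\rho=p_1/p_2=2^{k/2}e^{-|r|^2/4}$ is bounded. Weighting $P$ by $\rho(\omega_2)$ gives $(\omega_2,\omega_3,\dots)$ the law of $(\omega_1,\omega_2,\dots)$. This weight therefore removes one monomer from the tail.

LEMMA 4.2. *There are $U_j\in L^2(P;\mathbf R^d)$ with $\|U_j\|_2\le\sqrt{\kappa/j}+C/j$ such that*

$$E[(1-\rho(\omega_2))f]=\sum_jE[U_j\cdot\nabla_jf]$$

*for every bounded Lipschitz function $f$ of finitely many of $\omega_1,\omega_2,\dots$.*

PROOF. Let $V$ come from the minimizer in Lemma 4.1. It represents $E[\sigma_1f]$ in the required form, and $\|V_j\|_2=\sqrt{\kappa/j}$. It remains to treat $\zeta=1-\rho(\omega_2)-\sigma_1$.

Put $\zeta_n=E[\zeta\mid\omega_j,\ j\ge n]$, so that $\zeta_1=\zeta$. For $n\ge2$ and $\xi=|\omega_n|^2/n$,

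$$\zeta_n=1-\frac{p_{n-1}(\omega_n)}{p_n(\omega_n)}-\sigma_n=1-\Bigl(1-\frac1n\Bigr)^{-k/2}e^{-\xi/(2n-2)}-\frac{\xi-k}{2n}.$$

Taylor's formula in $1/n$ gives $|\zeta_n|\le C(1+\xi)^2n^{-2}$, and so $\|\zeta_n\|_2\le Cn^{-2}$.

The quantity $E[(\zeta_n-\zeta_{2n})f]$ is the mean conditional covariance of $\zeta_n$ and $f$ given $(\omega_j)_{j\ge2n}$. By (4.2),

$$|E[(\zeta_n-\zeta_{2n})f]|\le\frac Cn\Bigl(\sum_{j<2n}E|\nabla_jf|^2\Bigr)^{1/2}.$$

By the Riesz theorem this functional equals $\sum_{j<2n}E[U_j^{(n)}\cdot\nabla_jf]$, with $\|U^{(n)}_j\|_2\le C/n$. Take $U_j=V_j+\sum_nU_j^{(n)}$, where $n$ runs over the powers of two greater than $j/2$. $\square$

LEMMA 4.3. *For integers $2\le n<m/2$ and $f=f(\omega_1,\dots,\omega_m)$ in $C_b^\infty$,*

$$|\operatorname{Cov}_{M_m}(\rho(\omega_2),f)|\le\Bigl(1-\frac{2n}m\Bigr)^{-1/4}\Bigl\{\bigl(\sqrt{\kappa\log n}+C\bigr)M_m(|\nabla f|^2)^{1/2}+\frac Cn\bigl(\operatorname{Var}_{M_m}f\bigr)^{1/2}\Bigr\}.$$

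PROOF. We may assume $M_mf=0$. Let $\mathcal F=\sigma(\omega_1,\dots,\omega_n)$, $g=E[fW_m\mid\mathcal F]$ and $\bar U_j=E[U_j\mid\mathcal F]$. For $j<n$ we have $\nabla_jg=E[W_m\nabla_jf\mid\mathcal F]$.

To differentiate in $\omega_n$, translate $B_n$, and use the Cameron–Martin formula to remove the translation linearly over the interval $[n,2n]$. This leaves $W_m$ unchanged and gives

$$|\nabla_ng|\le E\Bigl[W_m\Bigl(\sum_{j=n}^{2n}|\nabla_jf|+|f|\,\frac{|B_{2n}-B_n|}{n}\Bigr)\Bigm|\mathcal F\Bigr].$$

So $g$ is bounded and Lipschitz. The covariance in the lemma equals $-E[(1-\rho(\omega_2))g]$. By Lemma 4.2 its absolute value is at most

$$\sum_{j<n}E\bigl[W_m|\bar U_j||\nabla_jf|\bigr]+E\Bigl[W_m|\bar U_n|\Bigl(\sqrt{n+1}\,|\nabla f|+|f|\,\frac{|B_{2n}-B_n|}n\Bigr)\Bigr].$$

Apply the Schwarz inequality with weight $W_m$. In the factors that do not contain $f$, remove the weight by (4.1) at time $2n$. The result follows because $\sum_{j<n}\|U_j\|_2^2\le\kappa\log n+C$, $\|U_n\|_2\le Cn^{-1/2}$, and $B_{2n}-B_n$ is independent of $\mathcal F$. $\square$

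Write $\Delta_sf=\mu_{s+1}f-\mu_sf$ and $\bar q_s=q_s\wedge q_{s+1}$.

PROPOSITION 4.1. *As $N\to\infty$, uniformly in $f$,*

$$\sum_{s=1}^{N-2}\bar q_s(\Delta_sf)^2\le(2\kappa+o(1))(\log N)\,\mathcal E(f).\tag{4.4}$$

*If $\eta>0$ is fixed, $n\to\infty$ and $n=o(N)$, then*

$$\Bigl(\sum_{\eta\le s/N\le1-\eta}\bar q_s(\Delta_sf)^2\Bigr)^{1/2}\le\bigl((2\kappa+o(1))(\log n)\,\mathcal E(f)\bigr)^{1/2}+\frac Cn\Bigl(\sum_sq_s\operatorname{Var}_{\mu_s}f\Bigr)^{1/2}.\tag{4.5}$$

PROOF. Let $\rho^+$ be $\rho(r_{s+2})$ normalized to have $\mu_s$-mean one. Let $\rho^-$ be $\rho(-r_{s-1})$ normalized to have $\mu_{s+1}$-mean one. The normalizing constants are at least $1$, since $M_m\rho(\omega_2)=\sqrt{m/(m-1)}$. We have

$$\Delta_sf=\operatorname{Cov}_{\mu_s}(\rho^+,f)-\operatorname{Cov}_{\mu_{s+1}}(\rho^-,f)+\bigl\{\mu_{s+1}(\rho^-f)-\mu_s(\rho^+f)\bigr\}.$$

Under both $\rho^+\mu_s$ and $\rho^-\mu_{s+1}$, the monomers other than $s$ and $s+1$ form independent tails of lengths $s$ and $N-s-1$. The term in braces is therefore unchanged when $f$ is replaced by $f-\Pi_sf$. Its absolute value is at most $C(J_s(f)/\bar q_s)^{1/2}$.

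To each covariance apply Lemma 4.3, conditionally on the opposite tail. The first covariance uses the right tail under $\mu_s$, and the second uses the left tail under $\mu_{s+1}$. So the three terms use the three parts of

$$\mathcal E_s=q_s\sum_{j>s}\mu_s(|\nabla_jf|^2)+q_{s+1}\sum_{j\le s}\mu_{s+1}(|\nabla_jf|^2)+aJ_s(f),$$

and $\sum_s\mathcal E_s\le\mathcal E(f)$. The Schwarz inequality over the three parts, followed by Minkowski's inequality over $s$, gives (4.5).

For (4.4), take $n=[\varepsilon m]$ in Lemma 4.3 and bound the variance by (4.2). For bounded $m$ use (4.2) alone. Since $\varepsilon$ is arbitrary,

$$\operatorname{Cov}_{M_m}(\rho(\omega_2),f)^2\le(\kappa+o(1))(\log N)\,M_m(|\nabla f|^2)$$

uniformly over $2\le m\le N$. Hence $\bar q_s(\Delta_sf)^2\le(2\kappa+o(1))(\log N)\mathcal E_s$ for all $s$. $\square$

4.3. *A test function of small energy.* The position of the pore along the chain can be estimated from the shape of the tails at each scale. We average these estimates over the scales.

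PROPOSITION 4.2. *There is a function $\delta(L)\to0$ with the following property. For all large $L$ and all $N\ge L$, there is a bounded Lipschitz function $\widehat S$ such that $|\widehat S-S|\le L$ and, for every $s$,*

$$\mu_s(|\nabla\widehat S|^2)\le\frac{1+\delta(L)}{2\kappa\log L},\qquad J_s(\widehat S)\le\frac{\delta(L)\,q_{s+1}}{\log L}.$$

PROOF. Fix a small $\varepsilon>0$ and take $\Phi=\phi(\langle h,\omega\rangle)$ from Lemma 4.1, with $h$ supported in $[1/K,K]$. Constants in this proof may depend on $\varepsilon$. For real $z$ define

$$\ell^\pm_{\lambda,z}(h)=\pm\lambda^{-3/2}\sum_jh\bigl(\pm(j-z)/\lambda\bigr)\cdot r_j.$$

Let $\alpha<\alpha'$ be fixed positive powers of $L$, put $\Lambda=\log(\alpha'/\alpha)$, and set

$$H(z)=z-\frac1{2\Lambda}\int_\alpha^{\alpha'}\bigl\{\phi(\ell^+_{\lambda,z}(h))-\phi(\ell^-_{\lambda,z}(h))\bigr\}\,d\lambda.$$

For large $L$ we have $|H(z)-z|\le\alpha'$. We write $H'$ for the derivative in $z$ and $\nabla H$ for the gradient in the positions.

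We first estimate these when $r_{s\pm j}=\pm\omega^\pm_j$, with $\omega^\pm$ independent and of law $P$. Suprema are over $|z-s|\le\sqrt\alpha$. For $\lambda\geq\alpha$ and every $p<\infty$,

$$\bigl\|\sup_z|\ell^\pm_{\lambda,z}(h)-\langle h,\theta_\lambda\omega^\pm\rangle|\bigr\|_p\le C_p\alpha^{-1/2},\tag{4.6}$$

and likewise for $h'$. Indeed, replacing $z$ by $s$ costs $O(\sqrt\alpha/\lambda)$, and replacing the sum by an integral costs $O(\lambda^{-1/2})$.

The gradient of $H(z)$ in $r_{s\pm t}$ is bounded by $C\Lambda^{-1}t^{-1/2}$, and it vanishes unless $\alpha/2K\le t\le2K\alpha'$. For $K\alpha\le t\le\alpha'/K$, (4.6) shows that it equals

$$-\frac1{2\Lambda}\int_0^\infty\lambda^{-3/2}(D_{t/\lambda}\Phi)(\theta_\lambda\omega^\pm)\,d\lambda=-\frac{(\mathcal A\Phi)(\theta_t\omega^\pm)}{2\Lambda\sqrt t},$$

up to an error whose supremum has $L^2$ norm $O(\alpha^{-1/2}\Lambda^{-1}t^{-1/2})$. Summing over $t$ and over both signs gives

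$$\sup_z|\nabla H(z)|^2\le\frac C\Lambda,\qquad E\sup_z|\nabla H(z)|^2\le\frac{1+\varepsilon+o(1)}{2\kappa\Lambda}.\tag{4.7}$$

Next let $\Xi(\omega)=\int_\alpha^{\alpha'}\dot\Phi(\theta_\lambda\omega)\,d\lambda/\lambda$, so that $E\Xi=\Lambda$. By (4.6),

$$H'(z)=1-\frac{\Xi(\omega^+)+\Xi(\omega^-)}{2\Lambda},$$

up to an error whose supremum has $L^4$ norm $O(\alpha^{-1/2})$. As a functional of $B$, the variable $\dot\Phi(\theta_\lambda\omega)$ has Malliavin derivative at time $u$ of $L^4$ norm at most $C\lambda^{-1/2}\mathbf 1_{\{u\le K\lambda\}}$. For $\Xi$ the corresponding bound is $C(u\vee\alpha)^{-1/2}\mathbf 1_{\{u\le K\alpha'\}}$. The Clark–Ocone formula and Burkholder's inequality give $\|\Xi-\Lambda\|_4^2\le C\Lambda$. Thus

$$\bigl\|\sup_z|H'(z)|\bigr\|_4\le C\Lambda^{-1/2}.\tag{4.8}$$

Let $H_1$ correspond to $[\alpha,\alpha']=[L^\varepsilon,L^{2\varepsilon}]$ and $H_2$ to $[L^{5\varepsilon},L^{1-\varepsilon}]$. Let $\widehat S(z)$ be the point of $[L/2,N-L/2]$ nearest to $H_2(H_1(z))$, and put $\widehat S=\widehat S(S)$. Then $|\widehat S-S|\le L$. If $s\wedge(N-s)\le L/4$, then $\widehat S(z)$ is a constant for $|z-s|\le1$, and both claimed bounds are trivial.

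For the other values of $s$, and $|z-s|\le1$, the point $H_1(z)$ lies in the range where (4.7) and (4.8) apply to $H_2$. Also, $\widehat S(z)$ depends only on monomers with $b<|j-s|\le2KL^{1-\varepsilon}$. By (4.1), expectations of nonnegative functions of these monomers under $\mu_s$ are at most $1+o(1)$ times those under $P\otimes P$.

The gradient of $H_2\circ H_1$ is $\nabla H_2+H_2'\nabla H_1$, and its second term has $L^2$ norm $O(1/\log L)$. Hence

$$\mu_s(|\nabla\widehat S|^2)\le\frac{1+\varepsilon+o(1)}{2\kappa(1-6\varepsilon)\log L}.$$

Since $\widehat S(s)$ is $\mathcal G_{s,b}$-measurable, (4.8) for $H_1$ and $H_2$, centered at $s+1$, gives

$$J_s(\widehat S)\le q_{s+1}\,\mu_{s+1}\bigl[(\widehat S(s+1)-\widehat S(s))^2\bigr]\le Cq_{s+1}(\log L)^{-2}.$$

Finally let $\varepsilon\to0$ sufficiently slowly with $L$. $\square$

4.4. *Proof of Theorem* 2.1 *and Corollary* 2.1. We use convergence of forms in the sense of Mosco [9]. Put $\mathcal E_N=\tau_N\mathcal E$ and let $\|\cdot\|$ be the norm of $L^2(\mu)$. For $F\in C[0,1]$, write $f_N\to F$ if $\|f_N-F(S/N)\|\to0$. The law of $S/N$ converges weakly to $q(u)\,du$, so this convergence preserves inner products.

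*Compactness.* Suppose $\|f_N\|$ and $\mathcal E_N(f_N)$ are bounded. Let $F_N$ interpolate $s/N\mapsto\mu_sf_N$ linearly, and be constant on the two end intervals. The weights $N\bar q_s$ are bounded below, and they converge to $q$ locally uniformly on $(0,1)$. By (4.4), $F_N$ is bounded in $H^1(0,1)$. By (4.2),

$$\|f_N-F_N(S/N)\|^2\le N^2\mathcal E(f_N)=O(1/\log N).$$

So every subsequence has a further subsequence along which, for some $F$,

$$f_N\to F,\qquad\max_s|\mu_sf_N-F(s/N)|\to0,\qquad\mathcal E_\infty(F)\le\liminf\mathcal E_N(f_N).\tag{4.9}$$

The last inequality follows from (4.4) and weak lower semicontinuity. If $f_N$ vanishes on $\{S\in A_N\}$, then $F$ vanishes on $A$, and the same estimates give $\|f_N\|^2\le C\mathcal E_N(f_N)$.

*Approximation.* For $F\in C^1[0,1]$ take $f_N=F(\widehat S/N)$ with $L=N/\log N$. Then $f_N\to F$, and Proposition 4.2 gives $\limsup\mathcal E_N(f_N)\le\mathcal E_\infty(F)$. If $F$ vanishes near $A$, then $f_N$ vanishes on $\{S\in A_N\}$ for large $N$. These two classes of $F$ are dense in the domains of the reflected and the killed limit forms, respectively.

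Now let $g_N\to G$. The 1-resolvent of $\mathcal E_N$ applied to $g_N$ minimizes $\mathcal E_N(f)+\|f\|^2-2\mu(fg_N)$. By the two properties above, it converges to the unique minimizer of the limit problem, which is the 1-resolvent of $Z$ applied to $G$.

For $t>0$ the function $e^{-t\xi}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+\xi)^{-1}$. Hence the semigroups satisfy $P_t^Ng_N\to P_tG$. Since $\mathcal E_N(P^N_tg_N)\le\|g_N\|^2/t$, (4.9) shows that the $\mu_s$-averages also converge, uniformly in $s$. Part (a) follows from the Markov property by induction on the number of times.

For (b), let $\mathsf G_N$ and $\mathsf G$ be the Green operators of the killed processes, on the time scale $\tau_N$. Then $\mathsf G_Ng_N$ minimizes $\mathcal E_N(f)-2\mu(fg_N)$ among functions that vanish on $\{S\in A_N\}$. The same argument gives $\mathsf G_Ng_N\to\mathsf GG$, with uniform convergence of the $\mu_s$-averages. By Kac's moment formula,

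$$E(T_N/\tau_N)^l=l!\,\mu_{s_N}(\mathsf G_N^l1)\longrightarrow l!\,\mathsf G^l1(u)=E_uT^l.$$

The limits are at most $l!\,\|\mathsf G1\|_\infty^l$, so they determine the law of $T$. This proves (b).

For the corollary, solve $(qF')'=-q$ with the substitution $u=(1+\sin\vartheta)/2$. The two values of $ET$ are

$$\frac14\int_{-\pi/2}^{\pi/2}\Bigl(\vartheta+\frac\pi2\Bigr)\cos^2\vartheta\,d\vartheta=\frac{\pi^2}{16},\qquad\frac14\int_0^{\pi/2}\vartheta\cos^2\vartheta\,d\vartheta=\frac{\pi^2-4}{64}.\qquad\square$$

4.5. *Proof of Theorem* 2.2. Let $e(t)=E[(S_t-S_0)^2]$. By the spectral theorem $e$ is nondecreasing, and

$$\lambda^2\int_0^\infty \exp(-\lambda t)\,e(t)\,dt=2\mathcal D(\lambda),\qquad\mathcal D(\lambda)=\min_f\{\mathcal E(f)+\lambda\|f-S\|^2\}.$$

We claim that

$$\mathcal D(\lambda)\sim\frac1{\kappa\log(1/\lambda)}\qquad\text{if }\lambda\to0\text{ and }\lambda N^2\log N\to\infty.\tag{4.10}$$

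Put $m=(\lambda\log(1/\lambda))^{-1/2}$. Then $m=o(N)$ and $2\log m\sim\log(1/\lambda)$. The choice $f=\widehat S$ with $L=m/\log m$ gives the upper bound in (4.10).

For the lower bound let $f$ be the minimizer and $g=f-S$. The upper bound implies $\|g\|\le Cm$. Choose $n=o(N)$ with $n/m\to\infty$ and $\log n\sim\log m$. Take $\chi\in C_c^1(0,1)$ with $0\le\chi\le1$, and put $c_s=\bar q_s\chi(s/N)$. Since $\Delta_sf=1+\Delta_sg$,

$$\sum_sc_s=\sum_sc_s\Delta_sf-\sum_sc_s\Delta_sg.$$

We have $|c_s-c_{s-1}|\le Cq_s/N$, so summation by parts bounds the last sum by $C\|g\|/N=o(1)$. Also $\sum_sq_s\operatorname{Var}_{\mu_s}f\le\|g\|^2=o(n^2)$. Thus (4.5) gives

$$\int_0^1\chi q\,du\le\bigl((2\kappa+o(1))(\log n)\,\mathcal E(f)\bigr)^{1/2}+o(1).$$

Letting $\chi\uparrow1$ proves (4.10).

By (4.10), the Laplace transforms of the nondecreasing functions $z\mapsto e(zt)\,\kappa\log t/(2t)$ converge to that of $z\mapsto z$. The continuity theorem for Laplace transforms gives convergence at $z=1$. $\square$

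**5. Proof for the swollen chain.** The tails are now dependent and are not Markov processes. We use three known facts instead.

(i) A Gaussian vector with nonnegative covariances is associated, so increasing events are positively correlated (Pitt [14]). This applies to $\widetilde X$, because $\nu>1/2$.

(ii) Marginals of log-concave functions are log-concave. A Gaussian measure with covariance $\Sigma$, reweighted by a log-concave function, satisfies $\operatorname{Var}f\le\|\Sigma\|\,E|\nabla f|^2$ (see Brascamp and Lieb [2]).

(iii) $P(\max_{[0,t]}X\le1)=t^{-(1-\nu)+o(1)}$ as $t\to\infty$ (Molchan [8]).

5.1. *Moving the pore.* We shift the thread near the pore by a smooth change of time, and multiply by a positive factor that restores the local variance. This preserves the sign constraints. For Brownian motion such transformations appear in Shepp [15]. The factor is the one that occurs in the projective invariance of fractional Brownian motion [7].

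Fix $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1/2,1/2]$. For small $\varepsilon>0$ set

$$\varphi(t)=t+\varepsilon\psi(t),\qquad w=(\varphi')^{-\nu},\qquad Y_t=w(t)\bigl(X_{\varphi(t)}-X_\varepsilon\bigr).$$

Let $\mathcal H$ be the Cameron–Martin space of $X$. By the spectral representation of $X$, if $g$ is in the Sobolev space $H^{\nu+1/2}(\mathbf R)$, then

$$\|g-g(0)\|_{\mathcal H}^2=c_\nu\int|\xi|^{2\nu+1}|\hat g(\xi)|^2\,d\xi.\tag{5.1}$$

LEMMA 5.1. *The kernel $D(t,u)=E[Y_tY_u]-Q(t,u)$ satisfies*

$$\|D\|_{\mathcal H\otimes\mathcal H}\le C\varepsilon,\qquad\|D(\cdot,u)\|_{\mathcal H}\le C\varepsilon\,\bigl(|u|\wedge|u|^{2\nu-1}\bigr).$$

PROOF. Put $\delta(t,u)=w(t)w(u)|\varphi(t)-\varphi(u)|^{2\nu}-|t-u|^{2\nu}$. The ratio

$$\frac{(\varphi(t)-\varphi(u))^2}{(t-u)^2\varphi'(t)\varphi'(u)}$$

is smooth in $(t,u,\varepsilon)$ and symmetric in $(t,u)$. It equals $1$ when $t=u$ or $\varepsilon=0$. Hence $\delta$ is $\varepsilon|t-u|^{2\nu+2}$ times a smooth function of $(t,u,\varepsilon)$. Since $2\nu+2>3$, its $C^3$ norm on bounded sets is $O(\varepsilon)$.

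Direct calculation gives

$$2D=w(u)\delta(t,0)+w(t)\delta(u,0)-\delta(t,u)+(w(u)-1)|t|^{2\nu}+(w(t)-1)|u|^{2\nu}.$$

Let $\eta(t)=\psi(t)|t|^{2\nu}$ and define $D_1$ by

$$2D=D_1+\eta\otimes(w-1)+(w-1)\otimes\eta.$$

We have $\eta\in\mathcal H$ because $\hat\eta(\xi)=O(|\xi|^{-1-2\nu})$, and $\|w-1\|_{\mathcal H}\le C\varepsilon$. So the two product terms obey the required bounds.

The function $D_1$ vanishes on both axes. We claim that for $p+p'\le3$,

$$|\partial_t^p\partial_u^{p'}D_1|\le C\varepsilon(1+|t|)^{2\nu-1-p}(1+|u|)^{2\nu-1-p'}.\tag{5.2}$$

For $|t|,|u|\le3$ this follows from the bound on $\delta$. For $|t|,|u|\ge1$ we have $D_1=\delta(t,0)+\delta(u,0)$, with $\delta(t,0)=|t-\varepsilon|^{2\nu}-|t|^{2\nu}$. For $|t|\le1$ and $|u|\ge3$ we have

$$D_1=\delta(t,0)+w(t)\bigl\{|u-\varepsilon|^{2\nu}-|u-\varphi(t)|^{2\nu}\bigr\}-\bigl\{|u|^{2\nu}-|u-t|^{2\nu}\bigr\}.$$

Both expressions vanish at $\varepsilon=0$, and differentiating in $\varepsilon$ gives (5.2). The remaining case is symmetric.

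Split $D_1$ by a smooth dyadic partition of unity into pieces supported where $1+|t|\asymp2^i$ and $1+|u|\asymp2^j$, for $i,j\geq0$. Apply $g\mapsto g-g(0)$ to each piece in both variables. This does not change their sum. Because $2\nu+1\le3$, (5.1) bounds the $\mathcal H\otimes\mathcal H$ norm of a piece at unit scale by its $C^3$ norm. By scaling and (5.2), piece $(i,j)$ has norm at most $C\varepsilon2^{-(1-\nu)(i+j)}$. These bounds are summable, which proves the first assertion.

The same argument in the variable $t$ alone needs only two derivatives. It gives the second assertion for $|u|\ge1$. For $|u|\le1$, use $D_1(\cdot,0)=0$ and (5.2) with $p'=1$. $\square$

The next lemma shows that this perturbation stays small under conditioning, however unlikely the conditioning event is. For probability measures, write $\chi^2(\gamma'\mid\gamma)=\|d\gamma'/d\gamma-1\|^2_{L^2(\gamma)}$.

LEMMA 5.2. *Let $I\subset\mathbf R\setminus\{0\}$ be compact, possibly empty. Let $K$ be the set of paths $x$ with $\operatorname{sgn}(t)x_t\ge0$ on $I$. For $\varepsilon\le\varepsilon_0$, the finite-dimensional laws satisfy*

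$$\chi^2\bigl(\operatorname{Law}(Y\mid Y\in K)\bigm|\operatorname{Law}(X\mid X\in K)\bigr)\le C\varepsilon^2,$$

*where $\varepsilon_0$ and $C$ depend only on $\nu$.*

PROOF. If finite sets increase to a dense subset of $I$, the conditioned laws converge in total variation. As $\chi^2$ is lower semicontinuous, we may take $I$ finite. Let $\mathcal T\supset I$ be a finite set of nonzero times, and let $\mathcal H_0$ be the span of $Q(\cdot,t)$, $t\in\mathcal T$. On $\mathcal T$ realize $X$ as a standard Gaussian element $\xi$ of $\mathcal H_0$.

Then $Y$ corresponds to the covariance operator $1+D_0$, where $D_0$ is the compression to $\mathcal H_0$ of the operator with kernel $D$. Its density relative to $X$ is proportional to $e^{\mathsf q}$, where

$$\mathsf q=\tfrac12\langle\xi,M\xi\rangle,\qquad M=(1+D_0)^{-1}D_0,\qquad\|M\|_{HS}\le C\varepsilon.$$

For $0\le z\le2$ let $\Lambda(z)=\log E[e^{z\mathsf q};K]$, and let $m_z$ be the mean of $\xi$ under the corresponding tilted and conditioned law. For small $\varepsilon$, fact (ii) gives this law Poincaré constant at most $2$. Therefore

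$$\Lambda''(z)\le4\|M\|_{HS}^2+2|Mm_z|^2,\qquad|dm_z/dz|\le\sqrt{2\Lambda''(z)}.$$

It follows that $\sup\Lambda''\le C\varepsilon^2+C|D_0m_0|^2+C\varepsilon^2\sup\Lambda''$. Moreover

$$1+\chi^2=\exp\{\Lambda(2)-2\Lambda(1)+\Lambda(0)\}\le\exp\{\sup\Lambda''\}.$$

So it suffices to prove $|D_0m_0|\le C\varepsilon$. By the second bound in Lemma 5.1, this follows if $\langle m_0,g\rangle\le C$ whenever $g\in\mathcal H_0$ satisfies $|g(t)|\le\bar g(t):=|t|\wedge|t|^{2\nu-1}$ on $I$.

For $h:I\to\mathbf R$ define

$$\Gamma(h)=-\log\frac{P(\widetilde X\ge h\text{ on }I)}{P(\widetilde X\ge0\text{ on }I)}.$$

This function is increasing, it is convex by (ii), and $\Gamma(0)=0$. Put $\tilde g(t)=\operatorname{sgn}(t)g(t)$. By the Cameron–Martin formula, the derivative of $z\mapsto\Gamma(z\tilde g)$ at $0$ is $\langle m_0,g\rangle$. Hence $\langle m_0,g\rangle\le\Gamma(\tilde g)\le\Gamma(\bar g)$.

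Now $\bar g\le\sum_{j\in\mathbf Z}p_jh_j$, where $p_j\propto2^{-(1-\nu)|j|}$ is a probability vector and $h_j=C2^{j\nu}\mathbf 1_{\{2^j\le|t|\le2^{j+1}\}}$. By (i) and scaling,

$$\Gamma(h_j)\le-\log P\bigl(\widetilde X_t\ge C\text{ for }1\le|t|\le2\bigr)<\infty.$$

By convexity the same bound holds for $\Gamma(\bar g)$. $\square$

5.2. *Upper bound.* We begin with the weights $q_s$. Fix $\vartheta\in(1-\nu,1/2)$. The function $Q(\cdot,1)\in\mathcal H$ is at least $1$ on $[1,\infty)$. So (iii), the Cameron–Martin formula and Hölder's inequality give

$$P(X\ge0\text{ on }[1,t])\ge ct^{-\vartheta},\qquad t\geq1.\tag{5.3}$$

Let $z_N=P(K(2N,2N))$. By (i), scaling and (5.3),

$$z_N\le P(K(s,N-s))\le Cz_N\Bigl(\frac N{s\wedge(N-s)}\Bigr)^\vartheta.$$

Define $\hat\mu_s$ in the same way as $\mu_s$, but condition on the smaller event $K(s+N,2N-s)$. This event has probability at least $z_N$. Since $2\vartheta<1$, we obtain

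$$q_s\ge c/N,\qquad\sum_sq_s^2\le C/N,\qquad\hat\mu_s\le CNq_s\,\mu_s.\tag{5.4}$$

Choose an integer $b_0\ge2\vee\varepsilon_0^{-1}$, and let $b\le n\le N$. Dilate the construction of Section 5.1 by $n$, with $\varepsilon=1/n$. The time change becomes $t\mapsto t+\psi(t/n)$. It maps

$$[-s-N,-1]\cup[1,2N-s]\quad\text{onto}\quad[-s-N,0]\cup[2,2N-s],$$

and $Y_t=X_t-X_1$ for $|t|\ge n$. Consequently, on $\mathcal G_{s,n}$, the conditioned processes $X$ and $Y$ give the laws of the first coordinate under $\hat\mu_s$ and $\hat\mu_{s+1}$.

Let $L_n$ be the density of $\hat\mu_{s+1}$ relative to $\hat\mu_s$ on $\mathcal G_{s,n}$. Lemma 5.2, with $I=\varnothing$ for the other coordinates, gives

$$\|L_n-1\|_{L^2(\hat\mu_s)}\le C/n.$$

For $n\ge N$ we have $L_n=1$.

By (ii), the law $\hat\mu_s$ conditioned on $\mathcal G_{s,2n}$ has Poincaré constant at most $Cn^{1+2\nu}$. Indeed, this bounds the trace of the Gaussian covariance of the inner monomers. Summing over $n=b,2b,4b,\dots$ below $N$,

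$$|\hat\mu_s[(L_b-1)f]|=\Bigl|\sum_n\hat\mu_s\bigl[\operatorname{Cov}(L_n,f\mid\mathcal G_{s,2n})\bigr]\Bigr|\le CN^{\nu-1/2}\,\hat\mu_s(|\nabla f|^2)^{1/2}.$$

Because $\Pi_sf$ is $\mathcal G_{s,b}$-measurable,

$$\hat\mu_{s+1}f-\hat\mu_sf=\hat\mu_{s+1}(f-\Pi_sf)-\hat\mu_s[L_b(f-\Pi_sf)]+\hat\mu_s[(L_b-1)f].$$

With the last bound in (5.4), this yields

$$\sum_s(\hat\mu_{s+1}f-\hat\mu_sf)^2\le CN^{2\nu}\mathcal E(f).$$

If $f$ vanishes on $\{S\in A_N\}$, it follows that $\max_s(\hat\mu_sf)^2\le CN^{1+2\nu}\mathcal E(f)$.

To return to $\mu_s$, use (5.4) and the Poincaré inequality (ii) for $\mu_s$:

$$\sum_sq_s|\mu_sf-\hat\mu_sf|\le C\sum_sq_s\bigl(Nq_s\operatorname{Var}_{\mu_s}f\bigr)^{1/2}\le C\bigl(N^{1+2\nu}\mathcal E(f)\bigr)^{1/2}.$$

Hence $(\mu f)^2\le CN^{1+2\nu}\mathcal E(f)$. The upper bound in Theorem 3.1 now follows from the variational formula

$$E_\mu T_N=\sup\bigl\{(\mu f)^2/\mathcal E(f):f=0\text{ on }\{S\in A_N\}\bigr\}.\tag{5.5}$$

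5.3. *Lower bound.* This part makes rigorous the observation in [3] that the chain must move a distance comparable to its diameter. Let $x^\pm$ denote the positive and negative parts of $x$, and put

$$F^\pm=N^{-1-\nu}\sum_{j=1}^{N-1}x_j^\pm,\qquad f=F^+\wedge F^-\wedge1.$$

Then $f=0$ when $S\in\{1,N-1\}$, and $|\nabla f|^2\le N^{-1-2\nu}$.

By (i) and (5.3), $P(K(s,N-s))\ge c/N$. The Schwarz inequality then gives $\mu_s(x_j^2)\le C\sqrt N$ for $|j-s|\le b+1$. Deleting the terms $j\in(s-b,s+b]$ from $F^\pm$ produces a $\mathcal G_{s,b}$-measurable approximation of $f$, and so $\sum_sJ_s(f)\le CN^{-3/2-2\nu}$. Altogether $\mathcal E(f)\le CN^{-1-2\nu}$.

For $N/4\le s\le3N/4$, (i) and scaling give

$$P\bigl(\widetilde X_t\ge N^\nu\text{ for }N/8\le|t|\le N/4\bigm|K(s,N-s)\bigr)\ge c.$$

On this event $f\ge1/9$ for large $N$. Since $q_s\ge c/N$, we conclude that $\mu f\ge c$. Substituting $f$ into (5.5) gives $E_\mu T_N\ge cN^{1+2\nu}$, which completes the proof of Theorem 3.1. $\square$

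## REFERENCES

[1] BISWAS, P. and CHERAYIL, B. J. (1995). Dynamics of fractional Brownian walks. *J. Phys. Chem.* **99** 816–821.

[2] BRASCAMP, H. J. and LIEB, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. *J. Funct. Anal.* **22** 366–389.

[3] CHUANG, J., KANTOR, Y. and KARDAR, M. (2001). Anomalous dynamics of translocation. *Phys. Rev. E* **65** 011802.

[4] DUBBELDAM, J. L. A., MILCHEV, A., ROSTIASHVILI, V. G. and VILGIS, T. A. (2007). Polymer translocation through a nanopore: A showcase of anomalous diffusion. *Phys. Rev. E* **76** 010801.

[5] FUKUSHIMA, M., OSHIMA, Y. and TAKEDA, M. (2011). *Dirichlet Forms and Symmetric Markov Processes*, 2nd ed. de Gruyter, Berlin.

[6] IMHOF, J.-P. (1984). Density factorizations for Brownian motion, meander and the three-dimensional Bessel process, and applications. *J. Appl. Probab.* **21** 500–510.

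[7] JORGENSEN, P., NEEB, K.-H. and ÓLAFSSON, G. (2018). Reflection negative kernels and fractional Brownian motion. arXiv:1805.02593.

[8] MOLCHAN, G. M. (1999). Maximum of a fractional Brownian motion: Probabilities of small values. *Comm. Math. Phys.* **205** 97–111.

[9] MOSCO, U. (1994). Composite media and asymptotic Dirichlet forms. *J. Funct. Anal.* **123** 368–421.

[10] MUTHUKUMAR, M. (1999). Polymer translocation through a hole. *J. Chem. Phys.* **111** 10371–10374.

[11] PALYULIN, V. V., ALA-NISSILA, T. and METZLER, R. (2014). Polymer translocation: The first two decades and the recent diversification. *Soft Matter* **10** 9016–9037.

[12] PANJA, D., BARKEMA, G. T. and BALL, R. C. (2007). Anomalous dynamics of unbiased polymer translocation through a narrow pore. *J. Phys.: Condens. Matter* **19** 432202.

[13] PANJA, D., BARKEMA, G. T. and KOLOMEISKY, A. B. (2013). Through the eye of the needle: Recent advances in understanding biopolymer translocation. *J. Phys.: Condens. Matter* **25** 413101.

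[14] PITT, L. D. (1982). Positively correlated normal variables are associated. *Ann. Probab.* **10** 496–499.

[15] SHEPP, L. A. (1966). Radon–Nikodym derivatives of Gaussian measures. *Ann. Math. Statist.* **37** 321–354.

[16] SUNG, W. and PARK, P. J. (1996). Polymer translocation through a pore in a membrane. *Phys. Rev. Lett.* **77** 783–786.
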